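\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CL}{\mathsf{CL}}
\newcommand{\CLP}{\mathsf{CLP}}
\newcommand{\NL}{\mathsf{NL}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\RNC}{\mathsf{RNC}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\CR}{\mathsf{Connected\ Reorientation}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}

\title{Minimum Dijoins and Connected Orientations\\ are in Catalytic Logspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A dijoin of a digraph is a set of arcs that meets every directed cut. Finding a cheapest dijoin and finding a cheapest $k$-arc-connected orientation of a graph are the two classical examples of submodular flow. The first contains minimum feedback arc set in planar digraphs. Both have had polynomial time algorithms for more than forty years.

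\medskip\noindent
We consider these problems in the catalytic model, where a logspace machine may borrow a large memory provided that it hands the contents back unchanged.

\medskip\noindent
Bipartite matching, linear matroid intersection and general matching were recently placed in polynomial time catalytic logspace ($\CLP$). Each of these results derandomizes a classical determinant algorithm. To our knowledge, no such algorithm was available for dijoins or for minimum cost orientations, and neither problem was known to be in catalytic logspace or in $\RNC$.

\medskip\noindent
We prove that both problems are in $\CLP$ when the costs are polynomially bounded, with $k$ part of the input. We construct a determinant whose monomials are the $k$-arc-connected orientations, which also puts both problems in $\RNC^2$. We then derandomize it by extending the threshold element compression of Agarwala, Alekseev and Vinciguerra.
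\end{abstract}

\section{Introduction}

\subsection{Catalytic Computing}

A catalytic machine, as defined by Buhrman et al.~\cite{BCKLS}, has a short work tape and a long \emph{catalytic tape}. The long tape starts with arbitrary contents, and it must hold the same contents when the machine halts. Logarithmic work space and polynomial catalytic space give the class $\CL$. Adding a polynomial time bound gives $\CLP$.

Buhrman et al.\ proved that $\TC^1\subseteq\CLP$. A decade later, Agarwala and Mertz~\cite{AM} showed that $\CLP$ contains bipartite matching, and Agarwala, Alekseev and Vinciguerra~\cite{AAV} extended this to linear matroid intersection. Arvind, Chakraborty and Datta~\cite{ACD} gave a catalytic reduction from search to weighted decision. Chakraborty et al.~\cite{CDKMS} then added matching in general graphs. Meanwhile, Chatterjee et al.~\cite{CGGRT} placed bipartite matching and the decision version of linear matroid intersection in $\NC$ (see also~\cite{KS}).

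All of these matching problems had long been known to be in $\RNC$. We ask whether the catalytic method can reach classical optimization problems for which even that was unknown.

\subsection{Dijoins and Connected Orientations}

A digraph is \emph{$k$-arc-connected} if at least $k$ arcs enter every nonempty proper set of vertices. In the problem $\CR$ we are given a digraph, arc costs and an integer $k$. We must reverse a cheapest set of arcs so that the result is $k$-arc-connected. The following are special cases.
\begin{itemize}
\item \textbf{Minimum dijoin:} find a cheapest set of arcs that meets every directed cut. For unit costs, Lucchesi and Younger~\cite{LY} proved that the optimum equals the largest number of disjoint directed cuts.
\item \textbf{Planar feedback arc set:} find a cheapest set of arcs that meets every directed cycle of a planar digraph.
\item \textbf{Minimum cost orientation:} given a cost for each direction of each edge, find a cheapest $k$-arc-connected orientation of an undirected or mixed graph. This is the optimization form of a theorem of Nash-Williams~\cite{NW}.
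\end{itemize}

These problems are the standard applications of the submodular flows of Edmonds and Giles~\cite{EG}, a framework that generalizes matroid intersection. Frank~\cite{Frank81,Frank82} gave combinatorial polynomial time algorithms for them, and Gabow~\cite{Gabow} gave faster ones. These algorithms keep a solution in memory and update it many times.

Frank and Tardos~\cite{FT} reduced the problems to weighted matroid intersection. One of their matroids, however, is described by exponentially many cut inequalities, and the reduction does not supply a matrix for it. Hence the algorithms for \emph{linear} matroid intersection do not apply.

\subsection{Isolation Lemma}

Mulmuley, Vazirani and Vazirani~\cite{MVV} showed that small random weights are likely to give a set family a unique lightest member. If they do not, then some element lies in one lightest set and is missing from another. Such an element is a \emph{threshold element}. Its weight is the difference of two optimum values, one that excludes it and one that includes it, and neither value involves the weight itself.

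The algorithms of~\cite{AM,AAV} turn this observation into memory. They read the weights from the catalytic tape. If isolation fails, they erase the weight of a threshold element and later recompute it from the other weights. Enough failures free enough space to run a sequential algorithm. This is an instance of the compress-or-random method~\cite{CLMP}, and it is the idea that we build on.

\subsection{Our Results}

Throughout the paper, costs are nonnegative integers written in unary.

\begin{theorem}\label{thm:main}
$$\CR\in\CLP.$$
\end{theorem}

\begin{corollary}\label{cor:apps}
A minimum cost dijoin, a minimum cost feedback arc set of a planar digraph, and a minimum cost $k$-arc-connected orientation of a mixed graph can each be found in $\CLP$.
\end{corollary}

We know of no earlier result that puts any of these problems in a standard subclass of $\mathsf P$. The proof has two further consequences. The first is a general criterion, Theorem~\ref{thm:general}: if a set family has a suitable generating polynomial, then a $\CLP$ algorithm for \emph{one} improvement step gives a $\CLP$ algorithm for the optimum. The second is a parallel algorithm, which to our knowledge is the first one of polylogarithmic depth for these problems.

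\begin{theorem}\label{thm:rnc}
$\CR$, and each problem in Corollary~\ref{cor:apps}, can be solved in $\RNC^2$.
\end{theorem}

\subsection{Proof Overview}

The first task is to find a determinant. For $k=1$, the matrix-tree theorem~\cite{Tutte} says that a minor of the weighted Laplacian sums over the spanning trees directed away from a root. Suppose that the arc weights form a circulation, with negative values allowed. Then the same minor also sums over the trees directed towards the root, so it vanishes unless the digraph is strongly connected. Moreover, a circulation stays a circulation when we reverse an arc and negate its value. One generic circulation therefore tests all orientations at once.

For general $k$ we use circulations whose values are $k\times k$ matrices of rank at most one. This gives a polynomial
$$G(\theta,y)=\sum_F c_F(\theta)\prod_{a\in F}y_a,$$
where $\theta$ describes the circulation, and $c_F\not\equiv0$ exactly when reversing $F$ gives a $k$-arc-connected digraph. The construction is inspired by Lov\'asz's geometric form of Dilworth truncation~\cite{Lovasz}. Its analysis uses linear network codes~\cite{KM,CLL}.

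The second task is to run a local search without storing the current solution. We split the catalytic tape into blocks. Each block holds a point $\theta$, isolating weights and two evaluation points, and these determine a set of arcs. We compare consecutive blocks as follows.
\begin{enumerate}
\item Read a solution from block $j-1$ and improve it once, obtaining $F'$.
\item Check that block $j$ yields a solution at least as cheap as $F'$.
\item If the check fails, then one entry of block $j$ lies in a short list that can be computed from the rest of the tape. This entry can be compressed.
\end{enumerate}
The solution of block $j$ depends on block $j$ alone, and block $j-1$ serves only to check it. So the recomputations nest to constant depth, although the search makes polynomially many steps.

Two issues arise that are absent from~\cite{AAV}.
\begin{enumerate}
\item The point $\theta$ may be a root of $c_{F'}$. We compute a non-root from $F'$ and move from it to $\theta$ one coordinate at a time, which exposes a compressible coordinate. This way of encoding roots appears in work of Atserias and Tzameret~\cite{AT}.
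\item We cannot compute the true optimum with an arc included or excluded. We use the lowest terms that survive cancellation instead, as Chakraborty et al.~\cite{CDKMS} do for perfect matchings. For a general family the set read from these terms need not be a solution. We repair this with two evaluation points that check each other.
\end{enumerate}

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} fixes notation and lists the subroutines we use. Section~\ref{sec:det} constructs the determinant. Section~\ref{sec:exchange} shows how to find one solution and how to improve it. Section~\ref{sec:threshold} develops the compression argument. Section~\ref{sec:final} assembles the algorithm. Routine reductions are left to the Appendix.

\section{Preliminaries}\label{sec:prelim}

We write $[q]=\{1,\dots,q\}$ and $y^F=\prod_{a\in F}y_a$. For a vector $w$ we write $w(F)=\sum_{a\in F}w_a$. The indicator vector of $F$ is $\mathbf 1_F$, and $\chi_x$ is the unit vector of a vertex $x$.

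\subsection{Catalytic Computation}

\begin{definition}[$\CLP$]
A $\CLP$ procedure is a deterministic Turing machine with a read-only input, a write-only output, $O(\log n)$ bits of work space and a catalytic tape of polynomial length. For every initial content $\tau$ of the catalytic tape, it halts in polynomial time with $\tau$ restored. It solves a search problem if it outputs a valid answer for every $\tau$.
\end{definition}

As in~\cite{AM,AAV}, the choice among several valid answers may depend on $\tau$.

We will compose a constant number of procedures in an acyclic way, recomputing each intermediate bit when it is needed. Every procedure in the composition receives a private section of the catalytic tape, and every call runs to completion. A procedure thus sees the same private contents each time it starts. It follows that \emph{during one run, each search procedure behaves as a fixed function of its input}. The composition is again a $\CLP$ procedure.

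\begin{theorem}[\cite{BCKLS}]\label{thm:tc}
Functions in logspace-uniform $\TC^1$ are computable in $\CLP$.
\end{theorem}

This covers $\NL$. It also covers products, determinants and adjugates of matrices over $\Z$ or $\Z[z]$, with polynomials given as coefficient lists~\cite{MV}.

\begin{theorem}[\cite{AM,AAV}]\label{thm:lmi}
A maximum matching of a bipartite graph can be found in $\CLP$. So can a largest common independent set of two matroids represented over $\Q$ by given integer matrices.
\end{theorem}

\subsection{Orientations}

The input digraph is $D=(V,A)$, with $n\ge2$ vertices, $m$ arcs and costs $w\in\Z_{\ge0}^A$. Parallel arcs are allowed, and loops are discarded. An arc $a$ goes from its tail $t(a)$ to its head $h(a)$. We fix a root $r$ and put $V'=V\setminus\{r\}$.

\begin{definition}[$\CR$]
For $F\subseteq A$, let $D_F$ be the digraph obtained by reversing the arcs of $F$. We call $F$ \emph{feasible} if $D_F$ is $k$-arc-connected. Given $D$, $w$ and $k\ge1$, the task is to output a feasible set of minimum cost, or to report that none exists.
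\end{definition}

Every vertex of a $k$-arc-connected digraph has in-degree at least $k$, so we assume $kn\le m$. Let $b_F$ be the in-degree vector of $D_F$, and let $i(X)$ be the number of arcs with both ends in $X$. Then
\begin{equation}\label{eq:cut}
\text{the number of arcs of $D_F$ entering $X$ is } b_F(X)-i(X).
\end{equation}

\begin{theorem}[\cite{Edmonds}]\label{thm:edmonds}
If at least $k$ arcs enter every nonempty $X\subseteq V'$, then the digraph has $k$ arc-disjoint spanning trees directed away from $r$.
\end{theorem}

\subsection{Graph Algorithms}

The next two lemmas are standard. Their proofs are in the Appendix.

\begin{lemma}\label{lem:paths}
Given a digraph, distinct vertices $x,x'$ and a number $\ell$, a $\CLP$ procedure finds $\ell$ arc-disjoint simple paths from $x$ to $x'$, or reports that they do not exist. In particular, by Menger's theorem, feasibility can be tested in $\CLP$.
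\end{lemma}

\begin{lemma}\label{lem:cycle}
Given a digraph with polynomially bounded integer arc lengths, a $\CLP$ procedure finds a negative cycle with the fewest arcs, or reports that there is no negative cycle.
\end{lemma}

\section{A Determinant for \texorpdfstring{$k$}{k}-Arc-Connected Orientations}\label{sec:det}

We first characterize the $k$-arc-connectivity of a single digraph $H$ on $V$. We then apply the characterization to all the digraphs $D_F$ together.

\subsection{Rank-One Circulations}

\begin{definition}[Rank-One Circulation]
A \emph{rank-one circulation} of $H$ assigns vectors $u_a,v_a\in\Q^k$ to each arc $a$, so that the matrices $\eta_a=u_av_a^{\top}$ satisfy
$$\sum_{h(a)=x}\eta_a=\sum_{t(a)=x}\eta_a\qquad\text{for every }x\in V.$$
Its \emph{Laplacian} $\Delta$ is the block matrix
$$\sum_a \chi_{h(a)}\bigl(\chi_{h(a)}-\chi_{t(a)}\bigr)^{\top}\otimes\eta_a$$
with the block row and block column of $r$ deleted. It has order $k(n-1)$.
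\end{definition}

The equation at $r$ follows by summing the equations at the other vertices.

\begin{lemma}\label{lem:singular}
If $H$ is not $k$-arc-connected, then every rank-one circulation of $H$ has a singular Laplacian.
\end{lemma}

\begin{proof}
There is a nonempty $X\subseteq V'$ with fewer than $k$ entering arcs or fewer than $k$ leaving arcs. The circulation equations say that
$$\sum_a\chi_{h(a)}\chi_{h(a)}^{\top}\otimes\eta_a=\sum_a\chi_{t(a)}\chi_{t(a)}^{\top}\otimes\eta_a.$$
Hence $\Delta^{\top}$ is the restriction to $V'$ of $\sum_a\chi_{t(a)}(\chi_{t(a)}-\chi_{h(a)})^{\top}\otimes\eta_a^{\top}$. This is the Laplacian of a rank-one circulation of the reverse of $H$. So we may assume that exactly $j<k$ arcs enter $X$.

Let $p\in(\Q^k)^{V'}$, and put $p_r=0$. For $x\in X$ we have
\begin{equation}\label{eq:rows}
(\Delta p)_x=\sum_{h(a)=x}u_a\bigl(v_a^{\top}p_x-v_a^{\top}p_{t(a)}\bigr).
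\end{equation}
The right side involves only the vectors $p_{x'}$ with $x'\in X$, and the $j$ scalars $v_a^{\top}p_{t(a)}$ for the arcs $a$ entering $X$. Regard these scalars as free variables. Then \eqref{eq:rows} defines a linear map $\Lambda$ on a space of dimension $k|X|+j$, and the image of $\Lambda$ contains every vector $(\Delta p)|_X$.

For $c\in\Q^k$, set $p_{x'}=c$ for all $x'\in X$, and set the scalar of each entering arc $a$ to $v_a^{\top}c$. Every term of \eqref{eq:rows} vanishes. So the kernel of $\Lambda$ has dimension at least $k$, and its rank is at most $k|X|+j-k<k|X|$. The rows of $\Delta$ that belong to $X$ are therefore dependent.
\end{proof}

\subsection{Circulations from Network Codes}

For the converse we run one linear network code both forwards and backwards. A \emph{code} assigns vectors $\alpha_a,\beta_a\in\Z^k$ to each arc of $H$. Let $M$ be the block matrix with
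$$M[x,x']=\sum_{h(a)=x,\ t(a)=x'}\beta_a\alpha_a^{\top},$$
and let $J=I-M[V',V']$. When $J$ is invertible, define
$$\Phi=J^{-1}M[V',r],\qquad \Psi=M[r,V']\,J^{-1}.$$
These consist of $k\times k$ blocks $\Phi_x$ and $\Psi_x$ for $x\in V'$. We also put $\Phi_r=\Psi_r=I$.

Let $\widehat\Phi$ and $\widehat\Psi$ be given by the same formulas with $\adj J$ in place of $J^{-1}$. For $x\in V'$, define
$$f_x=\det J\cdot\det\widehat\Phi_x,\qquad f'_x=\det J\cdot\det\widehat\Psi_x.$$
These are integer polynomials in the entries of the code. They have degree at most $4k^2n$, and Theorem~\ref{thm:tc} evaluates them in $\CLP$.

\begin{lemma}\label{lem:pivots}
Let $H$ be $k$-arc-connected. For each one of the polynomials $f_x$ and $f'_x$, a code at which it is nonzero can be found in $\CLP$.
\end{lemma}

\begin{proof}
For $f_x$, use Lemma~\ref{lem:paths} to find arc-disjoint simple paths $P_1,\dots,P_k$ from $r$ to $x$. On the arcs of $P_i$, let $\alpha_a=\beta_a$ be the $i$th unit vector. On all other arcs, let both be zero. Up to the order of the coordinates, $M$ is the direct sum of the adjacency matrices of the $k$ paths. Thus $M[V',V']$ is nilpotent, $\det J=1$ and $\Phi_x=I$. For $f'_x$, use paths from $x$ to $r$.
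\end{proof}

\begin{lemma}\label{lem:gauge}
Given a code at which all the polynomials $f_x$ and $f'_x$ are nonzero, a $\CLP$ procedure computes an integral rank-one circulation of $H$ with nonsingular Laplacian.
\end{lemma}

\begin{proof}
The matrices $J$, $\Phi_x$ and $\Psi_x$ are all invertible. For $x\in V'$, the definitions of $\Phi$ and $\Psi$ give
$$\Phi_x=\sum_{h(a)=x}\beta_a\alpha_a^{\top}\Phi_{t(a)},\qquad
\Psi_x=\sum_{t(a)=x}\Psi_{h(a)}\beta_a\alpha_a^{\top}.$$
Set $u_a=\Psi_{h(a)}\beta_a$ and $v_a=\Phi_{t(a)}^{\top}\alpha_a$, so that $\eta_a=\Psi_{h(a)}\beta_a\alpha_a^{\top}\Phi_{t(a)}$. By the first identity, the values entering $x$ sum to $\Psi_x\Phi_x$. By the second, so do the values leaving $x$. Hence this is a rank-one circulation.

The diagonal blocks of its Laplacian are $\Psi_x\Phi_x$, and the other blocks are $-\Psi_xM[x,x']\Phi_{x'}$. That is,
$$\Delta=\diag(\Psi_x)_{x\in V'}\cdot J\cdot\diag(\Phi_x)_{x\in V'},$$
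which is nonsingular. Finally, multiply every $u_a$ and $v_a$ by $\det J$. This scales $\Delta$ by a nonzero number, and the resulting integer vectors can be computed from $\det J$ and $\adj J$.
\end{proof}

Finitely many nonzero polynomials always have a common integer non-root. So the last three lemmas show that \emph{$H$ is $k$-arc-connected if and only if some rank-one circulation of $H$ has a nonsingular Laplacian}.

\subsection{All Orientations at Once}

We return to $D$. In this subsection, heads and tails refer to $D$, and vectors indexed by vertices are restricted to $V'$, so that $\chi_r=0$. Given vectors $u_a$ and $v_a$, define three matrices:
\begin{itemize}
\item $U$ is the $m\times k$ matrix with rows $u_a^{\top}$;
\item $R$ has the columns $(\chi_{h(a)}-\chi_{t(a)})\otimes v_a$;
\item $C_F$ has the column $\chi_{h(a)}\otimes u_a$ for $a\notin F$, and the column $\chi_{t(a)}\otimes u_a$ for $a\in F$.
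\end{itemize}
The vectors form a rank-one circulation of $D$ exactly when $RU=0$.

Negating $u_a$ for every $a\in F$ is a bijection between the rank-one circulations of $D$ and those of $D_F$. A reversed arc contributes
$$\chi_{t(a)}\bigl(\chi_{t(a)}-\chi_{h(a)}\bigr)^{\top}\otimes(-\eta_a)=\chi_{t(a)}\bigl(\chi_{h(a)}-\chi_{t(a)}\bigr)^{\top}\otimes\eta_a$$
to the Laplacian. Hence the Laplacian of the corresponding circulation of $D_F$ is $C_FR^{\top}$.

We need to read a circulation from an arbitrary string. Let $\theta$ consist of the vectors $v_a$ and an unconstrained $m\times k$ matrix $Z$. Define
\begin{equation}\label{eq:U}
U=\bigl(\det(RR^{\top})\,I-R^{\top}\adj(RR^{\top})\,R\bigr)Z.
\end{equation}
Then $RU=0$ for every $\theta$. With this choice of $U$, put
$$c_F(\theta)=\det(C_FR^{\top}),\qquad G(\theta,y)=\sum_{F\subseteq A}c_F(\theta)\,y^F.$$

\begin{lemma}\label{lem:G}
Each $c_F$ is an integer polynomial of degree at most $2m^2$, and the following hold.
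\begin{enumerate}
\item If $F$ is not feasible, then $c_F\equiv0$.
\item From $F$ and an integral rank-one circulation of $D_F$ with nonsingular Laplacian, one can compute in logspace an integer point $\theta$ with $c_F(\theta)\ne0$.
\item For integer $\theta$, the value $c_F(\theta)$ is computable in $\TC^1$. So is $G(\theta,y)$ for $y\in\Z[z]^A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The entries of $C_FR^{\top}$ have degree at most $2k(n-1)+2\le2m$, and the matrix has order at most $m$. This gives the degree bound. By Lemma~\ref{lem:singular}, an infeasible $F$ has $c_F(\theta)=0$ for all rational $\theta$, which proves item 1.

For item 2, let $(U^*,v)$ be the corresponding circulation of $D$, and take $\theta=(v,Z)$ with $Z=U^*$. The given Laplacian is nonsingular and has $R^{\top}$ as a right factor, so $R$ has full row rank. As $R$ is real, $\det(RR^{\top})\ne0$. Since $RU^*=0$, formula \eqref{eq:U} gives $U=\det(RR^{\top})\,U^*$. So $C_FR^{\top}$ is a nonzero multiple of the given Laplacian.

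For item 3, the claim about $c_F$ is immediate from its definition. Let $C(y)$ have the columns $(\chi_{h(a)}+y_a\chi_{t(a)})\otimes u_a$. We claim that
\begin{equation}\label{eq:G}
G(\theta,y)=\det\begin{pmatrix}\diag(1+y_a)&R^{\top}\\-C(y)&0\end{pmatrix}.
\end{equation}
Put $p_a=y_a/(1+y_a)$. By the Schur complement formula, the right side is $\prod_a(1+y_a)$ times the determinant of
$$\sum_a\Bigl(\bigl((1-p_a)\chi_{h(a)}+p_a\chi_{t(a)}\bigr)\otimes u_a\Bigr)\Bigl(\bigl(\chi_{h(a)}-\chi_{t(a)}\bigr)\otimes v_a\Bigr)^{\top}.$$
Each $p_a$ multiplies a matrix of rank at most one, so this determinant is multilinear in $p$. Its value at $p=\mathbf 1_F$ is $c_F$. It therefore equals $\sum_Fc_F\prod_{a\in F}p_a\prod_{a\notin F}(1-p_a)$, and \eqref{eq:G} follows.
\end{proof}

\section{A First Solution, and the Exchange Graph}\label{sec:exchange}

We now have a polynomial that lists the feasible sets. The local search also needs a starting point and a way to make progress.

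If costs are ignored, the problem reduces to linear matroid intersection. The reduction rests on the classical fact \eqref{eq:cut} that connectivity depends only on in-degrees.

\begin{lemma}\label{lem:start}
A $\CLP$ procedure finds a feasible set, or reports that none exists.
\end{lemma}

\begin{proof}
View the arcs as undirected edges. Put $\kappa_r=\deg(r)$, and $\kappa_x=\deg(x)-2k$ for $x\in V'$. If some $\kappa_x$ is negative, there is no feasible set.

Take two copies of the edge set. In each copy, an edge may choose one \emph{role}: it joins one of $k$ forests, or it selects one of its two ends. The ground set consists of the triples (copy, edge, role). The first matroid allows at most one role for each edge in each copy. The second requires each of the $2k$ forests to be acyclic, and each vertex $x$ to be selected at most $\kappa_x$ times in total. Both are direct sums of graphic and uniform matroids, so incidence and Vandermonde matrices represent them over $\Q$. We use Theorem~\ref{thm:lmi} to look for a common independent set of size $2m$.

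Suppose that a $k$-arc-connected orientation exists. Apply Theorem~\ref{thm:edmonds} to it and to its reverse. In copy 1, take $k$ disjoint spanning trees directed away from $r$, and let every other edge select its head. In copy 2, take $k$ disjoint spanning trees directed towards $r$, and let every other edge select its tail. Each $x$ is selected exactly $\kappa_x$ times, so we obtain a common independent set of size $2m$.

Conversely, take any such set. Since $2k(n-1)+\sum_x\kappa_x=2m$, every forest is a spanning tree and every $x$ is selected exactly $\kappa_x$ times. Define an orientation $H_1$ from copy 1 by directing the trees away from $r$ and every other edge towards its selected end. Define $H_2$ from copy 2 by directing the trees towards $r$ and every other edge away from its selected end.

For every $x$, the in-degree in $H_1$ and the out-degree in $H_2$ sum to $\deg(x)$. So $H_1$ and $H_2$ have the same in-degrees. By \eqref{eq:cut}, every vertex set is entered by equally many arcs in both. A nonempty set that avoids $r$ is entered by at least $k$ arcs of $H_1$. A proper set that contains $r$ is entered by at least $k$ arcs of $H_2$. Hence $H_1$ is $k$-arc-connected. We compute it with reachability queries and output the arcs on which it differs from $D$.
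\end{proof}

To improve a solution we use the cycle cancelling theorem for submodular flows. We state it for $0/1$ flows, in terms of in-degrees. Let $p$ be an integer function on the nonempty proper subsets of $V$ such that
$$p(X)+p(Y)\le p(X\cap Y)+p(X\cup Y)\quad\text{whenever }X\cap Y\neq\emptyset\text{ and }X\cup Y\ne V.$$
Let $B$ be the set of all $b\in\Z^V$ with $b(V)=m$ and $b(X)\ge p(X)$ for every such subset $X$.

\begin{definition}[Exchange Graph]
Suppose that $b_F\in B$. The \emph{exchange graph} $\mathcal E_F$ has vertex set $V$ and two kinds of arcs.
\begin{enumerate}
\item It contains each arc $a$ of $D_F$, with length $w_a$ if $a\notin F$ and length $-w_a$ if $a\in F$.
\item It contains an arc of length $0$ from $x$ to $x'\ne x$ whenever $b_F-\chi_x+\chi_{x'}\in B$.
\end{enumerate}
\end{definition}

\begin{theorem}[{\cite{Frank82,Zimmermann}; see \cite[Sections 2 and 5]{Fujishige} and \cite[Chapter 9]{Murota}}]\label{thm:cancel}
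Suppose that $b_F\in B$. Then $F$ has minimum cost among all sets with this property if and only if $\mathcal E_F$ has no negative cycle. If $K$ is a negative cycle with the fewest arcs, and $F'$ is the symmetric difference of $F$ with the arcs of the first kind on $K$, then $b_{F'}\in B$ and $w(F')<w(F)$.
\end{theorem}

\begin{lemma}\label{lem:improve}
Given a feasible set $F$, a $\CLP$ procedure outputs a cheaper feasible set if there is one, and outputs $F$ otherwise.
\end{lemma}

\begin{proof}
Take $p(X)=i(X)+k$, which satisfies the required inequality because $i$ is supermodular. By \eqref{eq:cut}, a set is feasible exactly when its in-degree vector lies in $B$.

The vector $b_F-\chi_x+\chi_{x'}$ lies in $B$ exactly when at least $k+1$ arcs of $D_F$ enter every set that contains $x$ and avoids $x'$. By Menger's theorem, this means that $D_F$ has $k+1$ arc-disjoint paths from $x'$ to $x$. So Lemma~\ref{lem:paths} constructs $\mathcal E_F$. Now apply Lemma~\ref{lem:cycle} and Theorem~\ref{thm:cancel}.
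\end{proof}

\section{Threshold Values}\label{sec:threshold}

We cannot simply iterate Lemma~\ref{lem:improve}, because we have no room to store a feasible set. This section shows how to represent such sets by data that is already on the catalytic tape.

\subsection{Compression and Decompression}

We first state the compression argument of~\cite{AM,AAV} in a general form.

\begin{definition}[Threshold Scheme]
Let $N$ and $d$ be polynomially bounded and computable in logspace, and let $q$ be the least power of two with $q\ge8Nd$. A \emph{seed} is a string $s\in[q]^N$. A \emph{threshold scheme} assigns to each position $i$ a set $\Theta_i\subseteq[q]$ of at most $d$ \emph{threshold values}. This set is computed in $\CLP$ from the input, from $i$, and from the entries of $s$ other than $s_i$. The seed is \emph{safe} if $s_i\notin\Theta_i$ for every $i$.
\end{definition}

A scheme may call search procedures. By Section~\ref{sec:prelim}, their answers are fixed during a run. Our claims about schemes will hold for every way of fixing them.

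\begin{lemma}\label{lem:compress}
Suppose that a search problem has a polynomial time algorithm, a threshold scheme, and a $\CLP$ procedure that solves it when given any safe seed. Then the problem is in $\CLP$.
\end{lemma}

\begin{proof}
Let $S$ be a polynomial bound on the space used by the polynomial time algorithm. Read $S$ seeds from the catalytic tape, each stored in $N$ cells of $\log q$ bits. The subroutines use other sections of the tape. Test each seed for safety, which does not alter it. If some seed is safe, use it to solve the problem.

Otherwise, compress each seed as follows. Find a position $i$ with $s_i\in\Theta_i$, and let $\ell$ be the rank of $s_i$ in $\Theta_i$. Copy cell $1$ into cell $i$. Then write the pair $(i,\ell)$ into cell $1$. Since
$$\lceil\log N\rceil+\lceil\log d\rceil+1\le\log q,$$
at least one bit of cell $1$ is unused. The seeds thus provide $S$ free bits, on which we run the polynomial time algorithm.

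To restore a seed, read $(i,\ell)$, and copy cell $i$ back into cell $1$ if $i\ne1$. Every entry other than $s_i$ now has its original value. Recompute $\Theta_i$ and write its $\ell$th element into cell $i$. All these steps take polynomial time and logarithmic work space.
\end{proof}

\subsection{Avoiding the Roots of a Polynomial}

\begin{definition}[Guard]
Let $\xi=(\xi_1,\dots,\xi_\ell)$ be a segment of the seed. A \emph{guard} for $\xi$ is a pair $(f,\pi)$. Here $f$ is an integer polynomial of degree at most $\delta$ in each of its $\ell$ variables, and $\pi\in\Z^\ell$. Both are determined by the input and the entries outside $\xi$, from which a $\CLP$ procedure can compute $\pi$ and evaluate $f$. The guard gives $\xi_i$ the threshold values
$$\{c\in[q]:f(\xi_1,\dots,\xi_{i-1},c,\pi_{i+1},\dots,\pi_\ell)=0\}$$
if this set has at most $\delta$ elements, and none otherwise.
\end{definition}

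When a segment has several guards, we take the union of their threshold values.

\begin{lemma}\label{lem:guard}
If the seed is safe, $(f,\pi)$ guards $\xi$, and $f(\pi)\ne0$, then $f(\xi)\ne0$.
\end{lemma}

\begin{proof}
We show by induction on $i$ that $f(\xi_1,\dots,\xi_i,\pi_{i+1},\dots,\pi_\ell)\ne0$. The case $i=0$ is the hypothesis. By the case $i-1$, the univariate polynomial in the definition is nonzero at $c=\pi_i$. So it has at most $\delta$ roots, and all its roots in $[q]$ are threshold values. By safety, $\xi_i$ is not one of them.
\end{proof}

\begin{lemma}\label{lem:witness}
Given a feasible set $F$, a $\CLP$ procedure finds an integer point $\theta$ with $c_F(\theta)\ne0$.
\end{lemma}

\begin{proof}
We first find a code for $H=D_F$ at which all $f_x$ and $f'_x$ are nonzero. Let the seed be the code itself. Guard it by each of these $2(n-1)$ polynomials, paired with its non-root from Lemma~\ref{lem:pivots}. Each entry gets at most $d=8m^2$ threshold values. By Lemma~\ref{lem:guard}, a safe seed is a code of the required kind.

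The threshold values of an entry depend only on the earlier entries. Since $q>d$, a polynomial time algorithm can choose a safe seed from left to right. So Lemma~\ref{lem:compress} finds the code in $\CLP$. Now apply Lemma~\ref{lem:gauge} and item 2 of Lemma~\ref{lem:G}.
\end{proof}

\subsection{Reading a Solution from the Tape}\label{sec:read}

Identify $A$ with $[m]$. Let $g(y)$ be a multilinear integer polynomial that can be evaluated over $\Z[z]$ in $\CLP$, and let $F'\subseteq[m]$. Consider three segments $\rho,\gamma,\gamma'\in[q]^m$ of the seed on which $g$ and $F'$ do not depend. Define positive weights
$$\omega_a=(mq+1)\,w_a+\rho_a.$$

For a multilinear polynomial $f$, let $f\langle\mu\rangle$ be the sum of its terms whose monomial $y^F$ has $\omega(F)=\mu$. The value $f\langle\mu\rangle(\xi)$ is the coefficient of $z^\mu$ in $f(\xi_1z^{\omega_1},\dots,\xi_mz^{\omega_m})$. Let $\ord_\xi f$ be the least $\mu$ for which this value is nonzero, or $\infty$ if there is none.

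For each $a$, write
$$g=g_a^-+y_a\,g_a^+,$$
where $g_a^-$ and $g_a^+$ do not contain $y_a$. These polynomials play the roles of the exclusion and inclusion matroids of~\cite{AAV}. They can be evaluated by setting $y_a$ to $0$ and to $1$ in $g$. The set that we read from the tape is
\begin{equation}\label{eq:E}
E=\{a:\ \omega_a+\ord_\gamma g_a^+<\ord_\gamma g_a^-\}.
\end{equation}
It is computable in $\CLP$, and it does not depend on $F'$.

Put $\mu=\ord_\gamma g$. For $a\in[m+1]$, let $\gamma^{[a]}$ be obtained from $\gamma$ by setting to zero every coordinate $a'<a$ with $a'\notin E$. We impose four rules.
\begin{enumerate}
\item[(R1)] The pair $(g\langle\omega(F')\rangle,\mathbf 1_{F'})$ guards $\gamma$.
\item[(R2)] If $\ord_\gamma g_a^-$ and $\ord_\gamma g_a^+$ are finite, then $\ord_\gamma g_a^--\ord_\gamma g_a^+-(mq+1)w_a$ is a threshold value for $\rho_a$, provided that it lies in $[q]$.
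\item[(R3)] If $\mu$ is finite, then for each $a\notin E$ the pair $(g_a^+\langle\mu-\omega_a\rangle,\gamma^{[a]})$ guards $\gamma'$.
\item[(R4)] For each $a$ such that $\nu_a=\ord_{\gamma'}g_a^+$ is finite, the pair $(g_a^+\langle\nu_a\rangle,\gamma')$ guards $\gamma$.
\end{enumerate}
Rule (R2) is the threshold element of~\cite{AM,AAV}. Its value does not depend on $\rho_a$, since $y_a$ occurs in neither $g_a^-$ nor $g_a^+$. The guards in (R1) and (R4) do not depend on $\gamma$, and those in (R3) do not depend on $\gamma'$. All these guards are multilinear. Hence the rules are allowed in a threshold scheme, and they give each entry at most $m+1$ threshold values.

\begin{lemma}\label{lem:read}
Suppose that the seed is safe and that $y^{F'}$ has a nonzero coefficient in $g$. Then $y^E$ has a nonzero coefficient in $g$, and $w(E)\le w(F')$.
\end{lemma}

\begin{proof}
The weights are positive, so the only subset of $F'$ with weight $\omega(F')$ is $F'$ itself. Hence $g\langle\omega(F')\rangle(\mathbf 1_{F'})\ne0$. By (R1) and Lemma~\ref{lem:guard}, we get $\mu\le\omega(F')$. Put $P=g\langle\mu\rangle$, so that $P(\gamma)\ne0$. For every $a$,
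$$P=g_a^-\langle\mu\rangle+y_a\,\partial_aP,\qquad\text{where }\partial_aP=g_a^+\langle\mu-\omega_a\rangle.$$

First, we show that $\omega(E)=\mu$. The numbers $\ord_\gamma g_a^-$ and $\omega_a+\ord_\gamma g_a^+$ are not both infinite, and by (R2) they are different. Since $\gamma_a\ne0$, the smaller one equals $\mu$. This gives two cases.
\begin{itemize}
\item If $a\in E$, then $g_a^-\langle\mu\rangle(\gamma)=0$, and so $\gamma_a\,\partial_aP(\gamma)=P(\gamma)$.
\item If $a\notin E$, then $\ord_\gamma g_a^+>\mu-\omega_a$, and so $\partial_aP(\gamma)=0$.
\end{itemize}
Every monomial of $P$ has weight $\mu$. Euler's identity therefore gives
$$\mu\,P(\gamma)=\sum_a\omega_a\gamma_a\,\partial_aP(\gamma)=\omega(E)\,P(\gamma),$$
and hence $\omega(E)=\mu$.

Next, we show that $\partial_aP(\gamma^{[a]})=0$ for every $a\notin E$. Suppose not. Then (R3) gives $\partial_aP(\gamma')\ne0$, so $\nu_a\le\mu-\omega_a$. Now (R4) gives $g_a^+\langle\nu_a\rangle(\gamma)\ne0$. Thus $\ord_\gamma g_a^+\le\mu-\omega_a$, contrary to the second case above.

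If $a\in E$, then $\gamma^{[a+1]}=\gamma^{[a]}$. If $a\notin E$, then
$$P(\gamma^{[a]})-P(\gamma^{[a+1]})=\gamma_a\,\partial_aP(\gamma^{[a]})=0.$$
So $P(\gamma^{[m+1]})=P(\gamma)\ne0$. The point $\gamma^{[m+1]}$ is zero outside $E$, so $P$ contains a monomial $y^F$ with $F\subseteq E$. Since $\omega(F)=\mu=\omega(E)$ and the weights are positive, $F=E$.

Finally,
$$(mq+1)\,w(E)\le\omega(E)\le\omega(F')\le(mq+1)\,w(F')+mq.$$
The costs are integers, so $w(E)\le w(F')$.
\end{proof}

\section{Final Algorithm}\label{sec:final}

It remains to link the blocks. This step uses nothing specific to orientations, so we state it for an arbitrary set family.

\begin{theorem}\label{thm:general}
Suppose that each input specifies a family $\mathcal F\subseteq2^{[m]}$, unary costs $w\in\Z_{\ge0}^m$, and an integer polynomial $G(\theta,y)=\sum_{F\in\mathcal F}c_F(\theta)\,y^F$. Suppose that the number of variables and a bound $\delta$ on the degree of the $c_F$ are polynomially bounded and computable in logspace. Assume that membership in $\mathcal F$ is decidable in $\CLP$, and that there are $\CLP$ procedures for the following tasks.
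\begin{enumerate}
\item $\mathsf{Start}$: output a member of $\mathcal F$, or report that $\mathcal F$ is empty.
\item $\mathsf{Improve}$: given $F\in\mathcal F$, output a cheaper member if there is one, and $F$ otherwise.
\item $\mathsf{Witness}$: given $F\in\mathcal F$, output an integer point $\theta$ with $c_F(\theta)\ne0$.
\item $\mathsf{Evaluate}$: given an integer point $\theta$, compute $c_F(\theta)$ for a given $F$, or $G(\theta,y)$ for a given $y\in\Z[z]^m$.
\end{enumerate}
Then a $\CLP$ procedure finds a minimum cost member of $\mathcal F$, or reports that $\mathcal F$ is empty.
\end{theorem}

\begin{proof}
Run $\mathsf{Start}$, and stop if $\mathcal F$ is empty. Otherwise, let $F_0$ denote its output. Put $T=w([m])+1$. Applying $\mathsf{Improve}$ to $F_0$ a total of $T$ times is an ordinary polynomial time algorithm. By Lemma~\ref{lem:compress}, it is enough to give a threshold scheme and to solve the problem from a safe seed.

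\emph{The seed.} It consists of $T$ blocks. Block $j$ holds four segments $\theta_j$, $\rho_j$, $\gamma_j$ and $\gamma'_j$. We take $d=\delta+m+1$. Neither $N$ nor $d$ depends on $q$.

\emph{The solution of a block.} Let $E_j$ be the set \eqref{eq:E} for the polynomial $g=G(\theta_j,\cdot)$ and the segments $\rho_j$ and $\gamma_j$. Let $F_j=E_j$ if $E_j\in\mathcal F$, and let $F_j=F_0$ otherwise. Then $F_j\in\mathcal F$ for every seed, and $F_j$ is computable in $\CLP$ from the input and block $j$.

\emph{The threshold values.} For $j\in[T]$, put $F'_j=\mathsf{Improve}(F_{j-1})$.
\begin{enumerate}
\item Guard $\theta_j$ by the pair $(c_{F'_j},\mathsf{Witness}(F'_j))$.
\item Impose (R1)--(R4) on $\rho_j,\gamma_j,\gamma'_j$, with $g=G(\theta_j,\cdot)$ and $F'=F'_j$.
\end{enumerate}
Each entry gets at most $d$ threshold values, and these do not depend on the entry itself. Those of block $j$ are computed from blocks $j-1$ and $j$ by one fixed composition of constantly many $\CLP$ procedures. So this is a threshold scheme.

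\emph{Solving the problem.} Suppose that the seed is safe. By Lemma~\ref{lem:guard}, $c_{F'_j}(\theta_j)\ne0$ for every $j$. By Lemma~\ref{lem:read}, $y^{E_j}$ has a nonzero coefficient in $G(\theta_j,\cdot)$, and $w(E_j)\le w(F'_j)$. In particular $E_j\in\mathcal F$, so $F_j=E_j$.

It follows that $w(F_j)\le w(F_{j-1})$, with strict inequality unless $F_{j-1}$ is optimal. Since $w(F_0)<T$, the set $F_T$ is optimal. We compute it from the last block and output it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal F$ be the family of feasible sets, and let $G$ be the polynomial of Section~\ref{sec:det}. By Lemma~\ref{lem:G}, only feasible sets occur in $G$, we may take $\delta=2m^2$, and $\mathsf{Evaluate}$ is available. Lemma~\ref{lem:paths} decides membership. Lemmas~\ref{lem:start}, \ref{lem:improve} and~\ref{lem:witness} provide $\mathsf{Start}$, $\mathsf{Improve}$ and $\mathsf{Witness}$. Now apply Theorem~\ref{thm:general}.
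\end{proof}

Corollary~\ref{cor:apps} follows from the logspace reductions in the Appendix. With true randomness, one block is enough.

\begin{proof}[Proof of Theorem~\ref{thm:rnc}]
Put $q=8m^2$. Choose all entries of $\theta$ and $\rho$ independently and uniformly from $[q]$, and let $\gamma$ be the all-ones vector. Compute the set $E$ of \eqref{eq:E} for $g=G(\theta,\cdot)$. Output $E$ if $c_E(\theta)\ne0$, and report infeasibility otherwise. By Lemma~\ref{lem:G}, this is an $\NC^2$ computation that never outputs an infeasible set.

Suppose that $F^*$ is an optimal feasible set. By the Schwartz--Zippel lemma, $c_{F^*}(\theta)\ne0$ with probability at least $1-2m^2/q=3/4$. Fix such a point $\theta$. By the isolation lemma~\cite{MVV}, with probability at least $1-m/q\ge3/4$, a unique set $F$ minimizes $\rho$ among the optimal sets that occur in $g$. Then $y^F$ is the unique monomial of $g$ of least $\omega$-weight, and \eqref{eq:E} gives $E=F$. The success probability is therefore greater than $1/2$. The other problems follow by the same reductions as before.
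\end{proof}

\section{Conclusion and Open Problems}

We have shown that threshold compression solves the two classical submodular flow problems in $\CLP$, by way of a new determinant for connected orientations. We leave three questions open.
\begin{enumerate}
\item Deterministic parallel algorithms. Is $\CR$ in $\NC$? One could try to apply the methods of~\cite{CGGRT} to the determinant \eqref{eq:G}.
\item Binary costs. We need small costs to bound both the degree in $z$ and the number of blocks.
\item Other submodular flows. Which of them have a generating polynomial that meets the hypotheses of Theorem~\ref{thm:general}?
\end{enumerate}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
We may assume that $\ell$ is at most the number of arcs. We use the usual reduction to matching~\cite{KUW}. The left side of a bipartite graph consists of the arcs and $\ell$ copies of $x$. The right side consists of the arcs and $\ell$ copies of $x'$. Join a left arc $a$ to its own right copy, and to every right arc that leaves $h(a)$. Join each copy of $x$ to the right arcs that leave $x$. Join each copy of $x'$ to the left arcs that enter $x'$.

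A family of $\ell$ arc-disjoint paths gives a perfect matching, in which every unused arc is matched to itself. Conversely, following a perfect matching from the copies of $x$ traces $\ell$ arc-disjoint trails to $x'$, and this can be done in logspace. We find the matching by Theorem~\ref{thm:lmi}. We then replace each trail by a shortest path from $x$ to $x'$ within its arcs, using $\NL$ queries.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cycle}]
It can be decided in $\NL$ whether two given vertices are joined by a walk with exactly $\ell$ arcs and length below a given bound. Use this to find the least $\ell\le n$, and then the first vertex $x$, such that there is a negative closed walk with $\ell$ arcs at $x$. If there is no such $\ell$, there is no negative cycle.

Otherwise, output such a walk one arc at a time, always taking the first arc after which it can be completed. This requires storing only $x$, the current vertex and two counters. The walk is a simple cycle. If it were not, it would split into two closed walks with fewer arcs, and one of them would be negative.
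\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
\emph{Dijoins.} Let $D$ be weakly connected. A directed cut is the set of arcs entering a nonempty proper vertex set that no arc leaves. So $F$ is a dijoin exactly when adding the reverses of its arcs makes $D$ strongly connected. Add a parallel copy of every arc, with cost $w(A)+1$, and take $k=1$. A set of original arcs is feasible in the new instance exactly when it is a dijoin. Since $A$ itself is a dijoin, no optimal set contains a copy.

\emph{Planar feedback arc sets.} Treat each weak component separately. Compute a planar embedding and the directed dual in logspace~\cite{AllMah,Reingold}. The directed cycles of a plane digraph correspond to the minimal directed cuts of its dual. Hence its feedback arc sets correspond to the dijoins of the dual.

\emph{Mixed graphs.} Direct each undirected edge in its cheaper direction, and let the cost of reversing it be the difference between its two costs. Let $W$ be the sum of these differences. Give each originally directed arc the cost $W+1$. A valid orientation exists exactly when the resulting instance has a feasible set of cost at most $W$. In that case an optimal set gives a cheapest orientation.
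\end{proof}

\end{document}
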